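\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Sm}{\mathbb{S}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\title[Lidskii's inequality and Krein's formula]{Lidskii's inequality and Krein's trace formula for commuting tuples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\{A_k\}_{k=1}^d$ and $\{B_k\}_{k=1}^d$ be two commuting tuples of Hermitian matrices. We prove that their joint eigenvalues can be enumerated so that
$$\sum_j|a_j-b_j|\leq c(d)\max_{1\leq k\leq d}\|A_k-B_k\|_1,$$
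with $c(d)$ independent of the size of the matrices. In particular, Lidskii's trace norm inequality holds for normal matrices up to an absolute constant.

For commuting tuples of bounded self-adjoint operators with $A_k-B_k\in L_1(H)$, we prove that there is a vector measure $\xi$ of mass at most $c(d)\max_k\|A_k-B_k\|_1$ such that, for all smooth $f$,
$$\Tr\big(f(A_1,\dots,A_d)-f(B_1,\dots,B_d)\big)=\int\nabla f\cdot d\xi.$$
\end{abstract}

\maketitle

\section{Introduction}

Let $\A=\{A_k\}_{k=1}^d$ and $\B=\{B_k\}_{k=1}^d$ be two commuting tuples of bounded self-adjoint operators whose differences $A_k-B_k$ are of trace class. No commutation between $\A$ and $\B$ is assumed. The subject of this paper is the functional
\begin{equation}\label{functional}
f\mapsto\Tr\big(f(\A)-f(\B)\big).
\end{equation}
For $d=1$ it is bounded by $\|f'\|_\infty\|A-B\|_1$. Two classical theorems express this fact. For matrices it is Lidskii's inequality $\sum_j|a_j-b_j|\leq\|A-B\|_1$ for the ordered eigenvalues \cite{Lid}. For operators it is Krein's trace formula \cite{Kre}, see also \cite{Pel}.

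The problem of extending eigenvalue inequalities of this kind to normal matrices, that is to $d=2$, goes back to Mirsky \cite{Mir}; its history is told in \cite{Bha}. For the Hilbert--Schmidt norm the extension is the Hoffman--Wielandt theorem \cite{HW}. For the operator norm it was proved up to an absolute constant by Bhatia, Davis and McIntosh \cite{BDM}, and the constant cannot be $1$ \cite{Hol}. For the trace norm, bounds independent of the size were known in special cases, such as when $A-B$ is also normal or when $A$ and $B$ are unitary \cite{Bha}, \cite{BDM}. Similarly, Skripka \cite{Skr} obtained a trace formula for tuples under the assumption that the segment from $\B$ to $\A$ consists of commuting tuples. To our knowledge, the general case of both questions has remained open.

The difficulty is that $\|f(\A)-f(\B)\|_1$ is not controlled by the Lipschitz constant of $f$, even for $d=1$ \cite{Far}. Following \cite{PS} and \cite{CPSZ}, Caspers, Sukochev and Zanin \cite{CSZ} found the optimal substitute
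\begin{equation}\label{weak}
\|f(\A)-f(\B)\|_{1,\infty}\leq c(d)\Lip(f)\max_k\|A_k-B_k\|_1;
\end{equation}
see \cite{Tia} for recent weak type results on more general Schur multipliers. For $n\times n$ matrices, \eqref{weak} bounds \eqref{functional} with a loss of $\log n$. No estimate of singular values can remove this loss, because \eqref{weak} is sharp. We show that the logarithm always cancels in the trace.

\begin{thm}\label{lidskii}
Let $\A$ and $\B$ be commuting $d$-tuples of Hermitian $n\times n$ matrices with joint eigenvalues $a_1,\dots,a_n$ and $b_1,\dots,b_n$ in $\R^d$. There is a permutation $\sigma$ such that
$$\sum_{j=1}^n|a_j-b_{\sigma(j)}|\leq c(d)\max_{1\leq k\leq d}\|A_k-B_k\|_1.$$
\end{thm}

\begin{thm}\label{krein}
Let $\A,\B\subset B(H)$ be commuting self-adjoint $d$-tuples with $A_k-B_k\in L_1(H)$. There is an $\R^d$-valued measure $\xi$ on the convex hull of the two joint spectra, with $\|\xi\|\leq c(d)\max_k\|A_k-B_k\|_1$, such that
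$$\Tr\big(f(\A)-f(\B)\big)=\int\nabla f\cdot d\xi,\qquad f\in C^\infty(\R^d).$$
\end{thm}

For $d\geq2$ only the divergence of $\xi$ is determined. We make no claim about absolute continuity of $\xi$ or about the growth of $c(d)$. As a corollary we extend the trace class case of Kato's theorem on the variation of discrete spectra \cite{Kat} to normal operators, see Corollary \ref{normal}. Both theorems follow from a more general inequality, in which the identity operator is replaced by an arbitrary approximate intertwiner.

\begin{thm}\label{main}
Let $\A$ and $\B$ be commuting self-adjoint $d$-tuples on finite dimensional Hilbert spaces $H_1$ and $H_2$. For every $T:H_2\to H_1$ and every Lipschitz function $f:\R^d\to\R$,
$$\big|\Tr\big(T^*(f(\A)T-Tf(\B))\big)\big|\leq c(d)\Lip(f)\|T\|_\infty\max_{1\leq k\leq d}\|A_kT-TB_k\|_1.$$
\end{thm}

The proof is a noncommutative quantitative rectifiability argument. The model to keep in mind is the Hilbert transform on a line in $\R^d$ with direction $\tau$. Its commutator with $x_k$ is $\tau_k$ times a fixed rank one operator. In Sections \ref{polar} and \ref{directions} we show that every bounded self-adjoint operator with trace class commutators resembles a superposition of such models, with errors that are square summable over all scales and locations. In Section \ref{diff} we show that $f$ is almost affine along the resulting lines, again with square summable errors. In Section \ref{proofs} we bound the contribution of each scale to the trace by a product of two errors.

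Several ideas are borrowed. Treating $f(\A)$ as an additional coordinate comes from \cite{CPSZ}, \cite{CSZ}, and the use of Clifford matrices from \cite{MP}. The overall scheme is modelled on \cite{Dor}, \cite{Jon}, \cite{DS}. We extract structure from the loss in a triangle inequality, as in \cite{CK}. Proposition \ref{pleijel} is an operator relative of Pleijel's identity \cite{Ple} and of the curvature method \cite{MV}, and Section \ref{diff} is a Bellman function argument in the spirit of \cite{NTV}.

\section{Preliminaries}

\subsection{General notation}
We assume $d\geq2$, as we may by adding a zero coordinate. The Schatten norms are denoted by $\|\cdot\|_p$. A \emph{symmetry} is a self-adjoint unitary, and $\{a,b\}=ab+ba$. We shall use the inequality $\||a|-|b|\|_2\leq\sqrt2\|a-b\|_2$ from \cite{AY}.

We also need the Weyl calculus \cite{And}. Let $Z=(Z_1,\dots,Z_d)$ be self-adjoint operators with $\|\lambda\cdot Z\|_\infty\leq|\lambda|$ for $\lambda\in\R^d$. Then $e^{i\lambda\cdot\tau}\mapsto e^{i\lambda\cdot Z}$ defines an operator valued distribution $g\mapsto g(Z)$ supported in the closed unit ball. So $g(Z)$ makes sense for every smooth $g$. On functions of a single linear form it agrees with the usual calculus.

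\subsection{The Clifford gradient}\label{setting}
In the situation of Theorem \ref{main}, rename $\A\oplus\B$ as $\A$ and put
$$X=\begin{pmatrix}0&T\\T^*&0\end{pmatrix},\qquad\varepsilon=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
The trace to be estimated equals $-\frac12\Tr(\varepsilon X[f(\A),X])$.

Let $\gamma_1,\dots,\gamma_d$ be anticommuting symmetries on $\mathbb{C}^{2^d}$ whose ordered products are orthogonal for the trace. Write $\gamma(x)=\sum x_k\gamma_k$. We tensor all operators with the identity of $\mathbb{C}^{2^d}$ and set
$$V_k=i[A_k,X],\qquad V=\sum_k\gamma_kV_k.$$
Thus $V$ is self-adjoint and anticommutes with $\varepsilon$. By homogeneity we assume
$$\|X\|_\infty\leq1,\qquad\Lip(f)\leq1,\qquad\|V\|_1\leq1.$$
Our goal is the estimate
\begin{equation}\label{goal}
|\Tr(\varepsilon X[f(\A),X])|\leq c(d).
\end{equation}

Let $e_x$ be the joint eigenprojections of $\A$. We write $Y_{xx'}=e_xYe_{x'}$ and $K\circ Y=\sum K(x,x')Y_{xx'}$, and we identify a function $\phi$ with $\phi(\A)$. Then
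\begin{equation}\label{entries}
(V_k)_{xx'}=i(x_k-x_k')X_{xx'},\qquad V_{xx'}=i\gamma(x-x')X_{xx'}.
\end{equation}

\subsection{Windows and small families}
A \emph{window} is a pair $(r,z)\in2^{\mathbb Z}\times\R^d$. In this window we replace $\A$, $V$ and $f$ by
$$r^{-1}\A-z,\qquad r^{-1}V,\qquad x\mapsto r^{-1}\big(f(rx+rz)-f(rz)\big).$$
\emph{From now on $\A,V,f$ denote these rescaled objects}, unless we refer to the original units. So $f(0)=0$, $\Lip(f)\leq1$, and \eqref{entries} still holds. Every expression below is a family indexed by the windows. For a scalar family $a$ and an operator family $Y$ put
$$\Sm(a)=\sum_{r\in2^{\mathbb Z}}r\int_{\R^d}a_{r,z}\,dz,\qquad\|Y\|_\star=\Sm(\|Y\|_2^2)^{1/2}.$$
We call $Y$ \emph{bounded} if $\|Y\|_\infty\leq C$ in all windows. We call it \emph{small}, and write $Y\approx0$, if $\|Y\|_\star\leq C$. We call $a$ \emph{negligible}, and write $a\sim0$, if $\Sm(|a|)\leq C$. A small family times a bounded one is small. The trace of a product of two small families is negligible.

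A \emph{test function} has the form $\phi(x)=\Phi(x,f(x))$, where $\Phi\in C_c^\infty(\R^{d+1})$ does not depend on the window. Since $|f(x)|\leq|x|$, this includes all $\phi\in C_c^\infty(\R^d)$; these we call \emph{plain}. \emph{Test kernels} in two or three variables are defined in the same way. The letters $\phi,\psi$ stand for test functions. The letter $\zeta$ stands for a plain cutoff with $0\leq\zeta\leq1$, equal to $1$ wherever required. Note that $\phi V\psi$ is bounded, because $\|X\|_\infty\leq1$.

Constants $C$, and those implicit in $O(\cdot)$, depend only on $d$ and on the auxiliary smooth functions and parameters that occur. They never depend on $\A,X,f$. While supports stay in a fixed bounded set, each of our estimates is polynomial in the parameters and in finitely many derivatives of these functions. We may therefore integrate the relations $\approx$ and $\sim$ against rapidly decreasing weights. In particular, by Fourier inversion a test kernel is such an integral of products of test functions. We call this \emph{separation of variables}.

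Suppose that $Y$ does not depend on $z$. Integrating in $z$ shows that $\|Y\psi\|_\star^2\leq C\sum_rr\|Y\|_2^2$. It also shows that $\phi Y\psi$ is small for all $\phi,\psi$ if and only if
\begin{equation}\label{band}
\sum_rr\sum_{|x-x'|\leq\lambda}\|Y_{xx'}\|_2^2\leq C(\lambda)\quad\text{for all }\lambda>0.
\end{equation}

Finally, let $U_y=\exp(iy\cdot(\A,f(\A)))$ for $y\in\R^{d+1}$. Conjugation by $U_y$ does not depend on $z$. Fix a Schwartz probability density $\beta$ on $\R^{d+1}$ whose Fourier transform is supported in the unit ball, and put
$$L^\flat=\int\beta(y)U_yLU_y^*\,dy.$$
Then $(L^\flat)_{xx'}=0$ for $|x-x'|>1$.

\section{Polar decompositions of the gradient}\label{polar}

The trace norm of $V$ decreases under averaging and under cutting into blocks. In both cases the total loss is at most $1$. In this section we turn these two facts into statements about polar decompositions.

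Let $p(y)=c(1+|y|^2)^{-d-2}$ be a probability density on $\R^{d+1}$. It is a mixture of Gaussians, so $\hat p>0$. Let $P_r$ be the map $Y\mapsto\int p(y)U_yYU_y^*dy$ in a window of scale $r$. The product $\Pi=P_rP_{2r}P_{4r}\cdots$ is the average against a density $\pi$ with
$$\hat\pi=\prod_{j\geq0}\hat p(2^{-j}\,\cdot)>0.$$
This density has an integrable gradient and a finite moment of order $d+2$. In the original units, put $S_r=\Pi V$ and choose a symmetry $v_r$ with $v_rS_{r/4}=|S_{r/4}|$.

In the window $(r,z)$ we write
$$S=\Pi V,\qquad R=\Pi^{-1}|S|,\qquad v=v_r,\qquad\tilde v=v_{2r}.$$
These operators are self-adjoint and independent of $z$. Integration by parts shows that $S$ is bounded. The symmetries $U_yvU_y^*$ and $U_y\tilde vU_y^*$ are called \emph{signs}.

\begin{lem}\label{signs}
{\rm(i)} The family $\phi R\psi$ is bounded, and for every sign $w$,
$$w\phi V\psi\approx\phi R\psi\approx\phi V\psi w,\qquad w\phi R\psi\approx\phi V\psi\approx\phi R\psi w.$$
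Moreover, $v\phi S\psi\approx\phi|S|\psi$.

{\rm(ii)} In the original units, let $R^\infty_{xx'}$ be the entry $R_{xx'}$ at the scale $r$ with $r/2<|x-x'|\leq r$, and let $R^\infty_{xx}=0$. Rescale $R^\infty$ like $V$. Then $\phi R\psi\approx\phi R^\infty\psi$.
\end{lem}
\begin{proof}
(i) Let $u$ be a symmetry with $uS=|S|$. For any symmetry $w$,
$$\|(w-u)|S|^{1/2}\|_2^2=2\|S\|_1-2\Tr(wS).$$
Both $S_{r/2}$ and $S_{r/4}$ are averages of $S_r$ against densities which dominate a multiple of $p$. Hence, for $w\in\{v,\tilde v\}$,
\begin{equation}\label{loss}
\sum_rr\int p(y)\|(U_y^*wU_y-u)S\|_2^2\,dy\leq C\sum_r\big(\|S_r\|_1-\|S_{r/4}\|_1\big)\leq C.
\end{equation}
Since $1/\hat\pi\in C^{d+2}$, there is $q\in L_2(dy/p)\subset L_1$ such that
$$\phi(\Pi^{-1}Y)\psi=\int q(y)\phi U_yYU_y^*\psi\,dy\quad\text{for all }Y.$$
So $\phi R\psi$ is bounded. Writing $\phi=\int\hat\Phi(y')U_{y'}dy'$, we get
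$$\|w\phi V\psi-\phi R\psi\|_2\leq\int(|\hat\Phi|*|q|)(y)\,\|(U_y^*wU_y-u)S\psi\|_2\,dy.$$
As $|\hat\Phi|*|q|\in L_2(dy/p)$, the Cauchy--Schwarz inequality and \eqref{loss} give $w\phi V\psi\approx\phi R\psi$. The same computation without $q$ gives the assertion about $S$. For the remaining signs, replace $\phi$ by $U_y^*\phi$. The other relations follow on multiplying by $w$ and taking adjoints.

(ii) Work in the original units and let $R_r$ denote $R$ at scale $r$. Fix $\lambda\geq1$, and let $\delta_r$ be the Hilbert--Schmidt norm of the part of $R_r-R_{2r}$ where $|x-x'|\leq\lambda r$. By (i), both $\phi R_r\psi$ and $\phi R_{2r}\psi$ differ from $v_{2r}\phi V\psi$ by small families. So $\sum_r\delta_r^2/r\leq C$ by \eqref{band}.

The diagonal blocks of $V$ vanish, so those of $R_r$ tend to $0$ as $r\to0$. By telescoping, the part of $R_r-R^\infty$ where $|x-x'|\leq\lambda r$ has norm at most $\sum_{r'\leq2\lambda r}\delta_{r'}$. Young's inequality now gives \eqref{band} for $R-R^\infty$.
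\end{proof}

The operator $R$ need not be positive. Locally, however, it has a positive model. For a half-open cube $Q\subset\R^d$, put $e=1_Q(\A)$ and define bounded families $\alpha_\pm\geq0$ and $\alpha$ by
$$eVe=\alpha_+^2-\alpha_-^2,\qquad\alpha_+\alpha_-=0,\qquad\alpha=\alpha_++\alpha_-.$$
``Supported in $Q$'' will mean compactly supported in the interior of $Q$.

\begin{lem}\label{model}
{\rm(i)} We have $\alpha_-\phi\alpha_+=\alpha_-Y+Y'\alpha_+$, where $\|Y\|_\star+\|Y'\|_\star\leq C\|\nabla\Phi\|_\infty$.

{\rm(ii)} If $\phi,\psi$ are supported in $Q$, then $\phi\alpha_\pm^2\psi\approx\frac12\phi(R\pm V)\psi$.

{\rm(iii)} If $\phi$ is supported in $Q$ and $\psi$ is arbitrary, then $\alpha_\pm v\phi R\psi\approx\pm\alpha_\pm\phi R\psi$.
\end{lem}
\begin{proof}
(i) Divide $Q$ into $2^{nd}$ equal cubes, with spectral projections $e_j$. Choose complementary projections $q_\pm$ which commute with every $e_j$ and satisfy $(q_+-q_-)e_jVe_j=|e_jVe_j|$. Then
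$$D_n:=\|eVe\|_1-\sum_j\|e_jVe_j\|_1=2\|q_-\alpha_+\|_2^2+2\|q_+\alpha_-\|_2^2.$$
In the original units let
$$F(s)=s^{-d}\int\|1_{z+[0,s)^d}\,V\,1_{z+[0,s)^d}\|_1\,dz.$$
Averaging over grids shows that $0\leq F\leq1$. If $Q$ has side $\ell$, then
$$\Sm(D_n)=\ell^d\sum_r\big(F(\ell r)-F(2^{-n}\ell r)\big)\leq n\ell^d.$$
On $Q$ write $\phi=\mathrm{const}+\sum_{n\geq1}\phi_n$, where $\phi_n$ is constant on the cubes of generation $n$ and $|\phi_n|\leq C2^{-n}\|\nabla\Phi\|_\infty$. The constant contributes nothing, and
$$\alpha_-\phi_n\alpha_+=\alpha_-(\phi_nq_-\alpha_+)+(\alpha_-q_+\phi_n)\alpha_+.$$
It remains to sum over $n$.

(ii) Let $\zeta$ be supported in $Q$. Put $G_\pm=\Pi(\zeta\alpha_\pm^2\zeta)\geq0$, $G=G_++G_-$ and $D=G_+-G_-=\zeta S\zeta$. Since $\pm D\leq G$, we have $\Tr(G|D|)\geq\|D\|_2^2$. Therefore
$$\|G-|D|\|_2^2\leq\|G\|_2^2-\|D\|_2^2=4\iint\|\alpha_-\zeta^2U_{y-y'}\alpha_+\|_2^2\,\pi(y)\pi(y')\,dy\,dy'.$$
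By (i) and the finiteness of the second moment of $\pi$, we get $G\approx|D|$. Lemma \ref{signs} and the inequality from \cite{AY} give $|D|=|vD|\approx\zeta|S|\zeta$. So $\Pi(\zeta(\alpha^2-R)\zeta)\approx0$. As $\hat\pi$ is locally bounded below, $\zeta\alpha^2\zeta\approx\zeta R\zeta$. This implies (ii).

(iii) Let $\alpha'_\pm$ belong to a cube containing the supports of $\phi$ and $\psi$. Put $B(a,b)=\Tr(a\phi b\bar\phi)$, and let $a=\alpha_\pm^2$, $b=\alpha_\mp^2$, $a'=\alpha_\pm'^2$, $b'=\alpha_\mp'^2$. In the identity
$$B(a,b')+B(a',b)=B(a,b)+B(a',b')-B(a-a',b-b'),$$
both terms on the left are nonnegative. The right side is negligible by (i) and (ii). Hence $\alpha_\pm\phi\alpha'_\mp\approx0$, and
$$\alpha_\pm(1\mp v)\phi R\psi\approx\alpha_\pm\phi(R\mp V)\psi\approx2\alpha_\pm\phi\alpha_\mp'^2\psi\approx0.$$
\end{proof}

Let $Y$ be an integral of families $\phi R\psi L$ with $L$ bounded. We put
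$$\|Y\|_\alpha=\|\alpha Y\|_\star,$$
where $Q$ is a cube in which all the $\phi$ are supported. We call $Y$ \emph{null} if $\|Y\|_\alpha\leq C$. Adding a small family to $Y$ changes $\|Y\|_\alpha$ by $O(1)$, and we use the same terms for such sums.

The number $\|Y\|_\alpha$ is finite a priori. Indeed, $\alpha=0$ once $r$ is much smaller than the gaps in the spectrum, and $R=O(1/r)$ for large $r$.

\begin{lem}\label{cube}
A change of the cube changes $\|Y\|_\alpha$ by $O(1)$.
\end{lem}
\begin{proof}
Take $\zeta$ supported in both cubes with $\zeta Y=Y$. Then $\zeta vY\approx vY$, and Lemma \ref{model}(iii) gives
$$\Sm\big(\Tr(Y^*V\zeta vY)\big)=\sum_\pm\pm\,\Sm\big(\Tr((\alpha_\pm Y)^*\alpha_\pm\zeta vY)\big)=\|Y\|_\alpha^2+O(\|Y\|_\alpha).$$
The left side does not involve the cube.
\end{proof}

\section{Directions and their symbolic calculus}\label{directions}

The \emph{direction operators} are $Z_k=\frac12\{v,\gamma_k\}$. They are self-adjoint, they commute with $v$, and $\|\lambda\cdot Z\|_\infty\leq|\lambda|$. The next proposition says that $R$ is almost a scalar in the Clifford algebra, and that its mass is almost uniformly distributed in the direction $Z$.

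\begin{prop}\label{pleijel}
{\rm(i)} We have $\phi[\gamma_k,R]\psi\approx0$ for $1\leq k\leq d$.

{\rm(ii)} For every plain $\varphi$, the family $\sum_k(\partial_k\varphi)R\psi Z_k$ is null.
\end{prop}
\begin{proof}
In the original units, define the finite number
$$\mathcal C^2=\sum_{x\neq x'}\sum_k\frac{\|[\gamma_k,R^\infty_{xx'}]\|_2^2}{|x-x'|}.$$
By Lemma \ref{signs}(ii), $\|\phi[\gamma_k,R]\psi\|_\star\leq C(1+\mathcal C)$. We shall compute one quantity in two ways.

{\bf Step 1.} Let $b=v^\flat$. Suppose that each of $Y_1,Y_2$ is, up to a small family, of the form $K\circ V$ or $K\circ R$ for a test kernel $K$. We claim that
\begin{equation}\label{conj}
\Tr(bY_1bY_2)\sim\Tr(Y_1Y_2).
\end{equation}
Indeed,
$$2\Tr(bY_1bY_2)=\Tr([b,Y_1][b,Y_2])+\Tr(b^2\{Y_1,Y_2\}),$$
and $1-b^2=\int\beta(y)(U_yvU_y^*-b)^2dy$. By Lemma \ref{signs}, every error term contains two small factors.

Let $\varphi$ be real and plain, and put $\Psi=\gamma(\nabla\varphi)$. Take $\zeta=1$ on a large ball, and a cube containing its support. Set
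$$\varrho_\pm=\zeta\alpha_\pm^2\zeta,\quad q_\pm=\tfrac12(1\pm b),\quad G_\pm=q_\pm\varrho_\pm q_\pm,\quad O_\pm=q_\pm\varrho_\mp q_\pm.$$
The same letters without index denote the sum over both signs, and $V_0=\varrho_+-\varrho_-=\zeta V\zeta$. The families $G_\pm,O_\pm$ are positive, $O\approx0$, and $G\approx\zeta R\zeta$. Let $W_\pm=G_\pm-O_\pm=\pm q_\pm V_0q_\pm$. Then
$$W:=W_++W_-=\tfrac12\{b,V_0\},\qquad W':=W_+-W_-=\tfrac12(V_0+bV_0b),$$
and $G+O=\frac12(\varrho+b\varrho b)$.

For self-adjoint $P$ let $B_P(Y,Y')=\Tr(YPY'P)$ and $B_P(Y)=B_P(Y,Y)$. This is a symmetric bilinear form, nonnegative on pairs of positive operators. If $P$ is bounded and $Y\approx Y'$, then
$$B_P\big(\tfrac12(Y+Y')\big)\sim B_P(Y,Y')\sim\tfrac12\big(B_P(Y)+B_P(Y')\big).$$
Combine this with \eqref{conj} and Lemma \ref{model}(i). For $\phi=\partial_k\varphi$ we obtain
\begin{equation}\label{scalar}
B_\phi(W)\sim B_\phi(V),\qquad B_\phi(G+O)\sim B_\phi(\varrho)\sim B_\phi(V).
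\end{equation}
Since $W=G-O$, it follows that $B_\phi(G,O)\sim0$.

{\bf Step 2.} Let $\Sigma=B_\Psi(W_+)+B_\Psi(W_-)$. We have
$$B_\Psi(G,O)\leq d\sum_kB_{\partial_k\varphi}(\gamma_kG\gamma_k,O).$$
Also $\|\gamma_kG\gamma_k-G\|_\star\leq C(1+\mathcal C)$ and $O\approx0$. So Step 1 gives $\Sm(B_\Psi(G,O))\leq C(1+\mathcal C)$, and therefore
\begin{equation}\label{lower}
\Sm(\Sigma)\geq\sum_\pm\Sm(B_\Psi(G_\pm))-C(1+\mathcal C).
\end{equation}

{\bf Step 3.} On the other hand, $2\Sigma=B_\Psi(W)+B_\Psi(W')$. Since $b$ has bounded range, here we may replace $V_0$ by $V$, so that $W$ and $W'$ no longer depend on $z$. We integrate in $z$ and average over all rotations of $\varphi$. Let $h$ be the radial average of the autocorrelation of $\varphi$. Denote its second partial derivatives by $h_{kl}$ and its second radial derivative by $h''$. Then $\partial_k\varphi(x)\partial_l\varphi(x')$ turns into $-h_{kl}(x-x')$.

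By \eqref{entries}, $\Psi V\Psi$ turns into $(\Delta h-2h'')\circ V$. Now $B_\Psi(W')\sim\Tr(\Psi V\Psi\,bVb)$. After the averaging we insert a partition of unity and apply \eqref{conj}. Thus $B_\Psi(W')$ contributes
$$\sum_{x,x'}(\Delta h-2h'')(x-x')\|V_{xx'}\|_2^2,$$
up to errors whose sum over the scales, with weight $r$, is $O(1)$. The contribution of $B_\Psi(W)$ is exactly
$$\sum_{x,x'}\Big(-\Delta h\,\|W_{xx'}\|_2^2+\frac12\sum_{k,l}h_{kl}\,\langle[\gamma_k,W_{xx'}],[\gamma_l,W_{xx'}]\rangle\Big).$$
Its first term is the contribution of $\sum_kB_{\partial_k\varphi}(W)$, so by \eqref{scalar} we may replace $W$ by $V$ there. The two terms with $\Delta h$ then cancel. In the last term we replace $W$ by $R^\infty$, at a total cost $O(1+\mathcal C)$.

Apply this to $t^{(1-d)/2}\varphi(\cdot/t)$, integrate against $dt/t$ over $[1,2]$, and sum over $r$. In the original units, $V$ and $R^\infty$ do not depend on the scale. With $\eta=x-x'$, the matrix $(h_{kl})$ is replaced by
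$$\int_0^\infty(\nabla^2h)(\eta/s)\frac{ds}{s^2}=-\frac{c_h}{|\eta|}P_{\eta^\perp},\qquad c_h=\int_0^\infty\frac{h(0)-h(u)}{u^2}\,du,$$
where $P_{\eta^\perp}$ is the orthogonal projection onto $\eta^\perp$. In particular, the term with $h''$ disappears. Since $h$ is positive definite, $c_h>0$ if $\varphi\neq0$.

Like $S^2$, the operator $R$ is a combination of even Clifford monomials. In an orthonormal basis starting with $\eta/|\eta|$, an even monomial which contains the first generator also contains another one. So the directions orthogonal to $\eta$ carry at least half of $\sum_k\|[\gamma_k,R^\infty_{xx'}]\|_2^2$. Together with \eqref{lower}, this gives
$$\frac{c_h}{8}\,\mathcal C^2+\int\sum_\pm\Sm(B_\Psi(G_\pm))\leq C(1+\mathcal C),$$
where the integral is over the rotations and dilations of $\varphi$. One fixed choice of $\varphi$ yields $\mathcal C\leq c(d)$, which proves (i).

{\bf Step 4.} For every $\varphi$ we now know that $\alpha_\pm q_\pm\Psi q_\pm\alpha_\pm$ is small, in mean square over rotations and dilations. Let $Y$ be the family in (ii), and let $p_\pm=\frac12(1\pm v)$. By (i) and the identity $p_\pm\gamma_kp_\pm=\pm Z_kp_\pm$,
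$$q_\pm\Psi q_\pm\alpha_\pm^2\psi\approx\pm Yp_\pm.$$
So $\alpha_\pm Yp_\pm$ is small in mean square. Also $\alpha_\pm Yp_\mp\approx\alpha_\pm p_\mp Y\approx0$ by Lemma \ref{model}(iii).

Thus $\alpha Y$, as a Hilbert space valued function on $SO(d)\times[1,2]$, has $L_2$-norm at most $C$. Its derivatives along invariant vector fields have the same form, with other functions $\varphi$. The Sobolev embedding theorem gives the pointwise bound (ii).
\end{proof}

A \emph{letter} is a family built from the signs and the $\gamma_k$ by sums, products, exponentials $e^{iL}$ with $L=L^*$, and integrals against rapidly decreasing weights. Lemma \ref{signs}, Proposition \ref{pleijel} and Duhamel's formula show that, for every letter $L$,
\begin{equation}\label{slide}
L\phi R\psi\approx\phi R\psi L,\qquad\text{and}\qquad\phi R\psi Z_k\approx\phi V_k\psi.
\end{equation}
An element $I$ of the algebra generated by letters and test functions is \emph{trivial} if $I\phi R\psi\approx0\approx\phi R\psi I$ for all $\phi,\psi$. By \eqref{slide}, the trivial elements form an ideal. It contains $[L,\phi]$, $L^\flat-L$, differences of signs, $[Z_k,\gamma_l]$ and $v-\sum\gamma_kZ_k$. Hence it also contains
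$$[Z_k,L]\qquad\text{and}\qquad1-\sum_kZ_k^2=\frac12\Big\{v,v-\sum_k\gamma_kZ_k\Big\}.$$
In particular, the Weyl calculus of $Z$ is multiplicative modulo trivial elements.

A \emph{symbol} is a test kernel $K(x,x',\tau)$ depending smoothly on $\tau\in\R^d$. We put
$$\Op(K)=\sum_{x,x'}R_{xx'}K(x,x',Z),\qquad\Gamma=\{(x,x',\tau):|\tau|=1,\ x-x'\in\R\tau\}.$$
The family $\Op(K)$ commutes with all letters up to small families. In conditions on symbols, the values $f(x),f(x')$ are treated as free variables. The ideal of smooth functions vanishing on the manifold $\Gamma$ is generated by $1-|\tau|^2$ and the functions
$$\eta_{kl}=(x_k-x_k')\tau_l-(x_l-x_l')\tau_k.$$

\begin{lem}\label{calculus}
{\rm(i)} If $K$ vanishes on $\Gamma$, then $\Op(K)\approx0$.

{\rm(ii)} Suppose that $K$ is plain in $x$ and that $\int K(x'+s\tau,x',\tau)\,ds=0$ for all $x'$ and all unit vectors $\tau$. Then $\Op(K)$ is null.
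\end{lem}
\begin{proof}
(i) Multiples of $1-|\tau|^2$ give small families, because $1-\sum Z_k^2$ is trivial. By \eqref{slide} and \eqref{entries},
$$\Op(\eta_{kl}K')\approx\sum_{x,x'}\big((x_k-x_k')V_l-(x_l-x_l')V_k\big)_{xx'}K'(x,x',Z)=0.$$

(ii) On $\Gamma$, the primitive of $K$ along $\tau$ has compact support. Extend it to a symbol $K_1$ which is plain in $x$. Then $K-\tau\cdot\nabla_xK_1$ vanishes on $\Gamma$. Separate the variables in $K_1$, and apply (i) and Proposition \ref{pleijel}(ii).
\end{proof}

\section{A Dorronsoro type estimate for Lipschitz functions}\label{diff}

The following proposition says that $f$ is almost affine in the direction $Z$ in most windows.

\begin{prop}\label{rademacher}
Let $K$ be a plain symbol supported where $|x|,|x'|<1/4$. Suppose that
$$\int s^nK(x'+s\tau,x',\tau)\,ds=0,\qquad n=0,1,$$
for all $x'$ and all unit vectors $\tau$. Then $f(\A)\Op(K)$ is null.
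\end{prop}

We prove it by telescoping a cubic expression over the scales. Fix a unit vector $\theta$ and put $c=\theta\cdot Z=\frac12\{v,\gamma(\theta)\}$. This operator commutes with $v$ and with $\gamma(\theta)$. Let $\chi:\R\to[0,1]$ be smooth and supported in $[1/2,\infty)$. Define
$$N(v)=\chi'(c)\gamma(\theta)+\big(\chi(c)-c\chi'(c)\big)v,\qquad E=\tfrac12\{N(v)^\flat,V\}.$$
Both are self-adjoint and independent of $z$. Since $\frac12\{N(v),v\}=\chi(c)$,
\begin{equation}\label{E}
\phi E\psi\approx\phi R\psi\,\chi(c).
\end{equation}
So $E$ is the part of $R$ whose direction is close to $\theta$. The particular form of $N$ makes $E$ insensitive, to first order, to the choice of $v$; see Lemma \ref{change}.

Let $\tilde E$ be the operator $E$ of scale $2r$, viewed in the window of scale $r$. It also satisfies \eqref{E}. For three points $x_1,x_2,x_3$ we abbreviate $s_a=\theta\cdot x_a$, $f_a=f(x_a)$ and $E_{ab}=E_{x_ax_b}$.

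\begin{lem}\label{long}
Let $K(x_1,x_2,x_3)$ be a test kernel supported where $\max|s_a-s_b|\leq10$ and $\max|x_a-x_b|\geq100$. Then $\sum K\Tr(E_{12}E_{23}E_{31})$ is negligible. The same holds if a factor $E$ is replaced by $EL^\flat$ for a letter $L$.
\end{lem}
\begin{proof}
Two sides of the triangle have length at least $50$. By a partition of unity, we may assume that two specified sides are longer than $40$. On these two sides insert a smooth cutoff supported where $|x-x'|>30$ and $|\theta\cdot(x-x')|<11$. Such a cutoff, multiplied by $\chi(\theta\cdot\tau)$, vanishes on $\Gamma$. After separation of variables, \eqref{E} and Lemma \ref{calculus}(i) provide two small factors.
\end{proof}

\begin{lem}\label{change}
For every test kernel $K$,
$$\sum K\Tr(\tilde E_{12}\tilde E_{23}\tilde E_{31})\sim\sum K\Tr(E_{12}E_{23}E_{31}).$$
\end{lem}
\begin{proof}
Separate the variables and exchange one factor at a time. Both $E$ and $\tilde E$ are averages of $\frac12\{N(w),V\}$ over signs $w$. Since the averages of $N(w)$ have bounded range, we may first replace $V$ by $\zeta V\zeta$. Up to complex conjugation, it is then enough to prove that
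$$\Tr\big((N(w)-N(v))\,\zeta V\zeta\,Y\big)\sim0,\qquad Y=\phi_1E'\phi_2E''\phi_3,$$
where $E',E''\in\{E,\tilde E\}$.

For a trivial letter $I$ put $\lambda(I)=\Tr(I\,\zeta R\zeta\,Y)$. Both $I\zeta R\zeta$ and $YI$ are small. Both $\zeta R\zeta$ and $Y$ commute with letters up to small families. Hence
$$\lambda(II')\sim0,\qquad\lambda([L,I])\sim0$$
for trivial letters $I,I'$ and any letter $L$. Write $\equiv$ for equality modulo such elements. The trace in question is $\sim\lambda((N(w)-N(v))v)$.

Put $\gamma=\gamma(\theta)$, $\delta=w-v$ and $\delta_c=\frac12\{\delta,\gamma\}$. Recall that $c$ commutes with $\gamma$ and $v$. Duhamel's formula gives
$$(N(w)-N(v))v\equiv\chi''(c)\delta_c\,\gamma v-c\chi''(c)\delta_c+\big(\chi(c)-c\chi'(c)\big)\delta v.$$
The congruences
$$\delta_c\,\gamma v\equiv\tfrac12\delta(v+\gamma v\gamma)=\delta\gamma c\equiv c\,\delta_c,\qquad\delta v\equiv\tfrac12\{\delta,v\}=-\tfrac12\delta^2\equiv0$$
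remain valid after multiplication by smooth functions of $c$. So the right side is $\equiv0$.
\end{proof}

Let $\mu$ be the uniform probability density on $[-1,1]$, and $\mu_t$ the one on $[-t,t]$. For $M=2^n$ with $n\geq3$, put
$$\varphi=\mu_{1/M}*\mu_{1/M^2}*\cdots,\qquad\bar\varphi=\varphi*\mu=M^{-1}\varphi(\cdot/M),\qquad\nu=\bar\varphi*\mu.$$
Then $\varphi$ is a smooth even probability density supported where $|s|\leq1/(M-1)$. Each of its derivatives is bounded by a power of $M$, and $\varphi'^2\leq2\|\varphi''\|_\infty\varphi$. Write $g_u=\varphi'(\cdot-u)$.

Fix an even function $\omega\in C_c^\infty(\R^d)$ with $\omega=1$ for $|x|\leq100$. Fix $\zeta_0\in C_c^\infty(\R^d)$, positive on the unit ball, with $\int\zeta_0^2=1$. Define
$$Y(t)=\Big(\big[(f(x)-f(x'))\,g_t(\theta\cdot(x-x'))\,\omega(x-x')\big]\circ E\Big)\zeta_0.$$
The family $\alpha Y(t)$ measures the slope of $f$ at position $t$ along the lines. Its variance is
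$$D(\chi)^2=\inf_F\int\nu(t)\,\|\alpha Y(t)-F\|_\star^2\,dt,$$
where $F$ runs over all families and $\alpha$ belongs to a fixed large cube.

\begin{lem}\label{bellman}
Let $\chi_0$ be a function of the same kind as $\chi$, with $\chi=1$ on its support. Then
$$D(\chi_0)^2\leq C(1+D(\chi)),$$
where $C$ is polynomial in $M$ and in finitely many derivatives of $\chi$ and $\chi_0$.
\end{lem}
\begin{proof}
Let $\Omega=\prod_{a<b}\omega(x_a-x_b)$. For a real function $J$ of the differences $f_a-f_b$, and real functions $h_1,h_2,h_3$ on $\R$, put
$$\Lambda_J(h_1,h_2,h_3)=\sum_rr\sum_{x_1,x_2,x_3}\Omega\,J\int_\R\prod_{a=1}^3h_a(s_a-t)\,dt\;\re\Tr(E_{12}E_{23}E_{31}).$$
We use $J=(f_2-f_1)(f_3-f_1)$, for which we omit the index, and $J=(f_1-f_2)^2$. In both cases the terms vanish for small $r$ and decay geometrically for large $r$. The last factor is symmetric in the three points. Inserting $1=\int\zeta_0(x_1)^2dz$ turns the kernel into a test kernel.

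{\bf Step 1.} Let $h$ be a dilate of $\varphi$ between $\varphi$ and $\bar\varphi$, and let $k=\frac12h(\cdot/2)$. The term of scale $2r$ in $\Lambda(h,h',h')$ equals the term of scale $r$ in $\Lambda(k,k',k')$, with $E$ replaced by $\tilde E$ and $\omega$ by $\omega(\cdot/2)$. By Lemmas \ref{change} and \ref{long}, these replacements change the sum by $O(1)$. Doing this $n$ times gives
$$\Lambda(\varphi,g_0,g_0)=\Lambda(\bar\varphi,\bar\varphi',\bar\varphi')+O(1).$$
We have $\bar\varphi'=\int\mu(u)g_u\,du$, and $\Lambda$ is invariant under simultaneous translation of its arguments. Hence $\Lambda(\bar\varphi,\bar\varphi',\bar\varphi')=\Lambda(\nu,g_0,g_0)-\mathcal G$, where
$$\mathcal G=\frac12\iint\mu(u)\mu(u')\Lambda(\bar\varphi,g_u-g_{u'},g_u-g_{u'})\,du\,du'.$$
Thus
\begin{equation}\label{telescope}
\mathcal G=\Lambda(\nu-\varphi,g_0,g_0)+O(1).
\end{equation}

{\bf Step 2.} We bound $\mathcal G$ from below. By Lemma \ref{long} we may delete the factor $\omega(x_2-x_3)$. Then, with $Y=Y(s+u)-Y(s+u')$,
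$$\mathcal G=\frac12\iiint\bar\varphi(s)\mu(u)\mu(u')\,\Sm\big(\Tr(Y^*EY)\big)\,ds\,du\,du'+O(1).$$
Writing $N=N(v)$, we have
\begin{equation}\label{factor}
\Tr(Y^*EY)=\re\sum_\pm\pm\Tr\big((\alpha_\pm Y)^*\alpha_\pm N^\flat Y\big).
\end{equation}
By Lemma \ref{model}(iii), $\pm\alpha_\pm N^\flat Y\approx\pm\alpha_\pm YN\approx\alpha_\pm YvN$. As $\frac12\{v,N\}=\chi(c)\geq\chi_0(c)^2$, it follows that
$$\Sm\big(\Tr(Y^*EY)\big)\geq\|\alpha Y\chi_0(c)\|_\star^2-C\|\alpha Y\|_\star.$$
The average of $\|\alpha Y\|_\star$ is at most $2D(\chi)$. Let $\Var_s$ be the variance of $t\mapsto\alpha Y(t)\chi_0(c)$ for the uniform measure on $[s-1,s+1]$. We have shown that
$$\int\bar\varphi(s)\Var_s\,ds\leq\mathcal G+C(1+D(\chi)).$$

Choose $|s_0|\leq1/4$ with $\Var_{s_0}\leq4\int\bar\varphi(s)\Var_sds$. For $s$ in the support of $\bar\varphi$, the intervals centred at $s$ and $s_0$ overlap in length more than $1/2$. So the squared distance between the two means is at most $C(\Var_s+\Var_{s_0})$. Hence the variance for $\nu=\bar\varphi*\mu$ is at most $C\int\bar\varphi(s)\Var_sds$. Up to a small family, $Y(t)\chi_0(c)$ is the family $Y(t)$ belonging to $\chi_0$. Therefore
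\begin{equation}\label{gain}
D(\chi_0)^2\leq C\big(1+|\mathcal G|+D(\chi)\big).
\end{equation}

{\bf Step 3.} Let $\mathcal U(u,u')=\Lambda_J(g_u,g_{u'},g_0)$ with $J=(f_1-f_2)^2$. This function is symmetric. We claim that, for $|u|,|u'|\leq2$,
\begin{equation}\label{claim}
|\mathcal U(u+u',u')-\mathcal U(u',u')|\leq C(1+\rho(u)),
\end{equation}
where
$$\rho(u)^2=\int\varphi(t)\|Y(t+u)-Y(t)\|_\alpha^2\,dt.$$

The difference in \eqref{claim} equals $\Lambda_J(g,g_0,g_{-u'})$ with $g=g_u-g_0$. Choose coordinates in which $\theta$ is the first basis vector. Let $\phi$ be the product of $\varphi(\theta\cdot x)$ and a smooth compactly supported probability density in the other coordinates. Put $E^1=E$, and put $E^k=E(Z_kj(c))^\flat$ for $k\geq2$, where $j$ is smooth and $j(s)=1/s$ for $s\geq1/2$. For $k\geq2$ the integral of $\partial_k\phi$ over $\theta^\perp$ vanishes. So the difference is exactly
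$$\Sm\Big(\re\sum_k\sum_{x_1,x_2,x_3}\Omega\,(f_1-f_2)^2g(s_1)\,\partial_k\phi(x_2)\,g_{-u'}(s_3)\Tr(E^k_{12}E_{23}E_{31})\Big).$$
We split $(f_1-f_2)^2=f_1^2-f_2^2-2f_2(f_1-f_2)$. For compactly supported families $Y_i\approx\Op(K_i)$, factorizing $E$ as in \eqref{factor} gives
\begin{equation}\label{pair}
\Sm\big(|\Tr(Y_1^*EY_2)|\big)\leq C(1+\|Y_1\|_\alpha)(1+\|Y_2\|_\alpha).
\end{equation}

In the term with $f_1^2$ we delete $\omega(x_2-x_3)$, using Lemma \ref{long}. The term then has the form in \eqref{pair}, with $x'=x_1$ and with symbols
$$\frac{\tau\cdot\nabla\phi(x)}{\theta\cdot\tau}\,\omega(x-x')\chi(\theta\cdot\tau)\,f(x')^2g(\theta\cdot x'),\qquad g_{-u'}(\theta\cdot x)\,\omega(x-x')\chi(\theta\cdot\tau)\,\zeta(x').$$
Here $\zeta$ is supported where $|\theta\cdot x'|\leq3$. On $\Gamma$, the factor $\omega$ equals $1$ wherever the other factors are nonzero. So both symbols have vanishing line integrals, and both families are null by Lemma \ref{calculus}(ii).

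In the other two terms we delete $\omega(x_1-x_3)$ and use \eqref{pair} with $x'=x_2$. The family with $x=x_3$ is null as before. In the term with $f_2^2$ the family with $x=x_1$ is null as well, because $\int g=0$. In the last term, that family is $\approx F_kL$ with $L$ bounded, where
$$F_k=\big[(f(x)-f(x'))\,g(\theta\cdot x)\,\omega(x-x')\,\partial_k\phi(x')\big]\circ E.$$

We have $\|F_k\|_\alpha^2=\int\|F_k\zeta_0(\cdot-a)\|_\alpha^2\,da$, where $a$ runs over a bounded set. Translate the window by $a$, and move the cube back by Lemma \ref{cube}. This gives
$$\|F_k\|_\alpha^2\leq C+2\int\|F_k^a\zeta_0\|_\alpha^2\,da,$$
where $F_k^a$ is defined with $g(\theta\cdot(x+a))$ and $\partial_k\phi(x'+a)$. The squared Hilbert--Schmidt norm is a sum over $x'$. For each $x'$ integrate in $a$, substituting $t=-\theta\cdot(x'+a)$ and using $\varphi'^2+\varphi^2\leq C\varphi$. The integral is then at most $C\rho(u)^2$. This proves \eqref{claim}.

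{\bf Step 4.} We have $\nu-\varphi=\int m(u)g_u\,du$, where $m$ is the compactly supported primitive of $\mu*\mu-\delta_0$. The function $m$ is odd, and $|m|\leq\mu*\mu$. The identity
$$2(f_2-f_1)(f_3-f_1)=(f_1-f_2)^2+(f_1-f_3)^2-(f_2-f_3)^2$$
gives
$$\Lambda(\nu-\varphi,g_0,g_0)=\int m(u)\Big(\mathcal U(u,0)-\frac12\mathcal U(-u,-u)\Big)du.$$
Since $\int m=0$, we may subtract $\mathcal U(0,0)$ from both values of $\mathcal U$. We pass from $(-u,-u)$ to $(0,0)$ through $(0,-u)$. By \eqref{claim}, the absolute value of the integral is at most $C+C\int(\mu*\mu)\rho$. Since $\varphi*\mu*\mu=\nu$ and $\varphi\leq C\nu$, this is at most $C(1+D(\chi))$. Now combine \eqref{telescope} and \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rademacher}]
Let $\chi_0$ be supported in $[3/4,\infty)$ and equal to $1$ on $[7/8,\infty)$. Choose $\chi_1,\chi_2,\dots$ supported in $[1/2,\infty)$, with $\chi_{j+1}=1$ on the support of $\chi_j$ and $\|\chi_j\|_{C^m}\leq C_m2^{jm}$. Put $D_j=1+D(\chi_j)$. By Lemma \ref{bellman},
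$$D_j^2\leq(2^jM)^{c(d)}D_{j+1}.$$
For fixed $\A,X,M$ we trivially have $D_j=O(2^j)$. Taking logarithms and iterating, we obtain $D(\chi_0)\leq M^{c(d)}$, with a new $c(d)$. From now on $\chi=\chi_0$.

For a function $g$ on $\R$, let $Y[g]$ be defined like $Y(t)$, with $g$ in place of $g_t$. Write $\varphi_n$ for the function $\varphi$ with $M=2^n$. The density $\nu$ is bounded below on $[-1,1]$. Hence, if $h$ has mean zero and is supported in $[-1,1]$,
\begin{equation}\label{mean}
\|Y[(\varphi_n*h)']\|_\alpha=\Big\|\int h(t)\alpha Y(t)\,dt\Big\|_\star\leq C2^{c(d)n}\|h\|_\infty.
\end{equation}

Let $g\in C_c^\infty(-\frac12,\frac12)$ have vanishing moments of order $0$ and $1$. Write $g=h_3'$ with $h_3$ compactly supported, and put $h_{n+1}=h_n-\varphi_n*h_n$. All $h_n$ have mean zero and are supported in $[-1,1]$. The step from $h_n$ to $h_{n+1}$ at most doubles every $C^m$-norm. Alternatively, it gains a factor $C2^{-n}$ at the cost of one derivative. So $\|h_n\|_\infty\leq C_m2^{-mn}\|g\|_{C^m}$ for every $m$, and $g=\sum_n(\varphi_n*h_n)'$. By \eqref{mean}, $Y[g]$ is null.

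Now let $K$ be as in the proposition. By a partition of unity in $\tau$, we may assume that on $\Gamma$ it is supported where $\theta\cdot\tau>7/8$. There it is a smooth function of $s=\theta\cdot(x-x')$, $x'$ and $\tau$, with two vanishing moments in $s$. Expand it into a Fourier integral in $(x',\tau)$. By Lemma \ref{calculus}(i), the family $\Op((f(x)-f(x'))K)$ is, up to a small one, an integral of families $Y[g]L$ with $L$ bounded. So it is null. Finally, $\Op(f(x')K)$ is null by Lemma \ref{calculus}(ii).
\end{proof}

\section{Proof of the main results}\label{proofs}

We first decompose $|x_1-x_2|^{-2}$ into pieces which have cancellation along lines.

\begin{lem}\label{kernel}
For every $\delta>0$ there is a smooth symmetric function $\kappa(x_1,x_2)$, supported where $|x_1|,|x_2|\leq2\delta$, with the following properties.

{\rm(i)} $\displaystyle\int_0^\infty\!\!\int_{\R^d}\kappa\Big(\frac{x_1}r-z,\frac{x_2}r-z\Big)dz\,\frac{dr}{r^3}=\frac2{|x_1-x_2|^2}$ for $x_1\neq x_2$.

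{\rm(ii)} There are smooth functions $\Theta,G,G_{klmn}$ of $(x_1,x_2,\tau)$, supported where $|x_1|,|x_2|\leq5\delta$, such that
\begin{equation}\label{split}
\kappa=\Theta+(1-|\tau|^2)G+\sum\eta_{kl}\,G_{klmn}\,\eta_{mn}
\end{equation}
and $\int s^j\Theta(x_1,x_2+s\tau,\tau)\,ds=0$ for $j=0,1$, all $x_1,x_2$ and all unit vectors $\tau$.
\end{lem}
\begin{proof}
Let $a\in C_c^\infty(-\delta,\delta)$ be even and equal to $1$ near $0$. Let $b$ be a smooth probability density supported where $|x|<\delta$. On a line $x(s)$ parametrized by arc length, put
$$\kappa(x(s_1),x(s_2))=(s_2-s_1)\,\partial_{s_1}^3\partial_{s_2}^3\Big(a(s_2-s_1)\int_{s_1}^{s_2}(s-s_1)(s_2-s)\,b(x(s))\,ds\Big).$$
This is symmetric and independent of the parametrization. The inner integral is annihilated by $\partial_{s_1}^2\partial_{s_2}^2$. So $\kappa$ vanishes near the diagonal, and it is smooth.

With $u=|x_1-x_2|$ and $h(u)=a(u)u^3/6$, we have $\int\kappa(x_1-z,x_2-z)dz=-uh^{(6)}(u)$. Since $-\int_0^\infty u^2h^{(6)}(u)\,du=2h'''(0)=2$, we get (i).

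Integration by parts gives, for every unit vector $\tau$,
\begin{equation}\label{moments}
\int s^j\kappa(x_1,x_1+s\tau)\,ds=0,\qquad j=-1,0,1.
\end{equation}
For $y\perp\tau$ and $j=0,1$ put $m_j=\int s^j\kappa(x_1,x_1+y+s\tau)\,ds$. By \eqref{moments}, $m_j=0$ at $y=0$. Differentiating \eqref{moments} with exponent $j-1$ in $\tau$ shows that $\nabla_ym_j=0$ at $y=0$ as well.

Choose $b_0,b_1\in C_c^\infty(-\delta,\delta)$ with $\int s^ib_j(s)\,ds=\delta_{ij}$ for $i,j\in\{0,1\}$. For $x_2=x_1+y+s\tau$ put $\Theta=\kappa-m_0b_0(s)-m_1b_1(s)$, and extend $\Theta$ smoothly to all $\tau$. It has the required vanishing moments. On $\{|\tau|=1\}$ the function $\kappa-\Theta$ vanishes to second order along $\Gamma$, which gives \eqref{split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove \eqref{goal}. Choose $\delta$ so that the cube $Q=[-10\delta,10\delta)^d$ lies in the ball $|x|<1/8$. By \eqref{entries}, $V_{12}V_{21}=|x_1-x_2|^2X_{12}X_{21}$. Put
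$$K=(f_2-f_1)\kappa,\qquad q=\sum_{x_1,x_2}K(x_1,x_2)\Tr(\varepsilon V_{12}V_{21}).$$
By Lemma \ref{kernel}(i), $\Tr(\varepsilon X[f(\A),X])$ is a constant multiple of $\int_1^2\Sm(q_t)\,dt$. Here $q_t$ is the family $q$ for the original data dilated by $1/t$. These data satisfy our standing assumptions, so it is enough to prove that $q$ is negligible.

Substitute $eVe=\alpha_+^2-\alpha_-^2$. Since $\varepsilon\alpha_\pm=\alpha_\mp\varepsilon$ and $K$ is antisymmetric,
$$q=2\sum_\pm\sum_{x_1,x_2}K(x_1,x_2)\Tr(\varepsilon e_{x_1}\alpha_\pm^2e_{x_2}\alpha_\pm^2).$$
We treat the upper sign; the other is the same. Let $\zeta$ be supported in $Q$ and equal to $1$ for $|x|\leq6\delta$. Let $\psi$ be plain, equal to $1$ on $Q$ and supported where $|x|<1/4$. For a test function $\phi$ and a bounded family $P$, put
$$\mathcal T(\phi,P)=\Tr(\varepsilon\phi\,\alpha_+^2\,\zeta P\zeta\,\alpha_+^2).$$
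By Lemma \ref{model}(i), $\alpha_+\varepsilon\phi\alpha_+=\alpha_+\varepsilon Y+\varepsilon Y'\alpha_+$ with $Y,Y'$ small. Also, $\alpha_+^2$ is the product of $eVe$ and a projection. Therefore
\begin{equation}\label{last}
\Sm(|\mathcal T(\phi,P)|)\leq C\big(\|\alpha\zeta P\zeta V\psi\|_\star+\|\alpha\zeta P^*\zeta V\psi\|_\star\big).
\end{equation}
In particular, $\mathcal T(\phi,P)$ is negligible if $P$ is trivial.

Multiply \eqref{split} by $f_2-f_1$ and separate $x_1$ from $(x_2,\tau)$. Put the functions of $x_1$ into $\phi$. Put the functions of $(x_2,\tau)$, evaluated at $(\A,Z)$, into $P$. The order of the factors in $P$ matters only up to trivial elements. There are three kinds of terms.

For the terms coming from $\Theta$, the family $\zeta P\zeta V\psi$ is, up to a small one, of the form $\Op(K')v$ or $f(\A)\Op(K')v$. Here $K'$ satisfies the assumptions of Proposition \ref{rademacher}. The same is true for $P^*$. These families are null by Lemma \ref{calculus}(ii) and Proposition \ref{rademacher}. By Lemma \ref{cube} and \eqref{last}, these terms are negligible.

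For the terms containing $1-|\tau|^2$, the element $P$ is trivial.

In a term containing $\eta_{kl}\eta_{mn}$, we order the factors so that $\eta_{kl}$ acts on the first copy of $\alpha_+^2$ and $\eta_{mn}$ on the second. By Lemma \ref{model}(ii), each copy then becomes $\Op(K'')\frac{1+v}2$ up to a small family, with $K''$ vanishing on $\Gamma$. Both are small by Lemma \ref{calculus}(i), so these terms are negligible too.
\end{proof}

From here on, $\A$, $\B$ and $f$ have their original meaning.

\begin{proof}[Proof of Theorem \ref{lidskii}]
By Birkhoff's theorem and Kantorovich--Rubinstein duality \cite[Theorem 1.14]{Vil},
$$\min_\sigma\sum_j|a_j-b_{\sigma(j)}|=\sup_{\Lip(f)\leq1}\Tr\big(f(\A)-f(\B)\big).$$
Apply Theorem \ref{main} with $T=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{krein}]
Let $\Omega$ be the convex hull of the spectra. Let $f$ be real and smooth, with $|\nabla f|\leq1$ on $\Omega$.

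The inequality of Theorem \ref{main}, with $\Lip(f)$ replaced by $1$, extends to $T\in L_1(H)$. Indeed, approximate $T$ in $L_1$ by finite rank operators, and approximate $\A,\B$ in norm by commuting tuples with finite spectra in $\Omega$. Then restrict to finite dimensional reducing subspaces, and extend $f|_\Omega$ to a $1$-Lipschitz function.

For smooth $K(x,x')$, let $K\circ Y$ now denote the double operator integral with $\A$ on the left and $\B$ on the right. It is defined by Fourier inversion, it is multiplicative in $K$, and it is bounded on $L_1(H)$ and on $B(H)$. We have $(x_k-x_k')\circ1=A_k-B_k$. So $K\circ1\in L_1(H)$ whenever $K$ vanishes on the diagonal.

Let $m=\exp(-|x-x'|^2/r^2)$ and $T=(1-m)\circ1$. Multiplication by $m$ is contractive on $L_1(H)$ and on $B(H)$. Hence
$$T\in L_1(H),\qquad\|T\|_\infty\leq2,\qquad\|A_kT-TB_k\|_1\leq2\|A_k-B_k\|_1.$$
Moreover,
$$\Tr\big(f(\A)-f(\B)\big)=\Tr\big(T^*(f(\A)T-Tf(\B))\big)+\Tr\big([(2m-m^2)(f(x)-f(x'))]\circ1\big).$$
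The first term is at most $c(d)\max_k\|A_k-B_k\|_1$ in absolute value. In the second term write
$$f(x)-f(x')=\sum_k\partial_kf(x)(x_k-x_k')+\sum_{k,l}G_{kl}(x,x')(x_k-x_k')(x_l-x_l')$$
with smooth $G_{kl}$. The multiplier $(x_l-x_l')(2m-m^2)$ has norm $O(r)$ on $L_1(H)$. So the second term is bounded by $3\sum_k\|A_k-B_k\|_1+O(r)$. Letting $r\to0$ and using homogeneity, we get
$$|\Tr(f(\A)-f(\B))|\leq c(d)\max_k\|A_k-B_k\|_1\,\sup_\Omega|\nabla f|$$
for all smooth real $f$. The Hahn--Banach and Riesz representation theorems in $C(\Omega;\R^d)$ now produce $\xi$.
\end{proof}

\begin{cor}\label{normal}
Let $A,B\in B(H)$ be normal operators with $A-B\in L_1(H)$. List their isolated eigenvalues of finite multiplicity, with repetitions. After adding points of the essential spectrum to the lists, one can enumerate them so that
$$\sum_j|a_j-b_j|\leq c\,\|A-B\|_1,$$
where $c$ is an absolute constant.
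\end{cor}
\begin{proof}
Pass to real and imaginary parts. If $\dim H<\infty$, this is Theorem \ref{lidskii}. Otherwise let $\Sigma$ be the common essential spectrum, and let $\Sigma_\delta$ be its closed $\delta$-neighbourhood. Only finitely many eigenvalues lie outside $\Sigma_\delta$. By Theorem \ref{krein} and mollification,
$$\sum f(a_j)-\sum f(b_j)\leq c\|A-B\|_1$$
for every $1$-Lipschitz $f$ which vanishes on $\Sigma_\delta$.

Apply Kantorovich--Rubinstein duality in the plane with $\Sigma_\delta$ collapsed to a point. We get a partial matching of these eigenvalues of cost at most $c\|A-B\|_1$, where an unmatched eigenvalue pays its distance to $\Sigma_\delta$.

Let $\delta\to0$ and pass to a diagonal subsequence. Each eigenvalue then either has an eventually constant partner, or is eventually unmatched, or has partners approaching $\Sigma$. In the last two cases we match it with a nearest point of $\Sigma$. Fatou's lemma gives the estimate.
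\end{proof}

\end{document}
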